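\documentclass{amsart}

\usepackage{amssymb,amsfonts,mathtools}
\usepackage[all]{xy}
\usepackage[margin=25truemm]{geometry}
\usepackage{hyperref}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bT}{\mathbb T}
\newcommand{\bG}{\mathbb G}
\newcommand{\Einf}{\mathbb E_\infty}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\TJF}{\mathrm{TJF}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\TAF}{\mathrm{TAF}}
\newcommand{\Otop}{\mathcal O^{\mathrm{top}}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
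\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\AVar}{AVar}
\DeclareMathOperator{\BT}{BT}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Topological Jacobi Forms at Every Chromatic Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which higher abelian groups have an analogue of the oriented elliptic curve at chromatic height $n$. The Morava $E$-theory of a product $X$ of integral Eilenberg--Mac Lane spaces comes from a spectral abelian scheme if and only if $X$ carries a nondegenerate quadratic class of degree $n+2$. For example, $K(\bZ,2)\times K(\bZ,n)$ qualifies at every height $n\ge2$, and $K(\bZ,\frac n2+1)$ qualifies exactly when $n\equiv2\pmod 4$. We construct theta bundles on these abelian schemes and obtain topological Jacobi forms at every height, both over Lubin--Tate spectra and over topological automorphic forms.
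\end{abstract}

\maketitle

\section{Introduction}

The circle-equivariant elliptic cohomology of Lurie and Gepner--Meier \cite{LurieII,GM} is built on the universal oriented elliptic curve $\cE$. The spectra of topological Jacobi forms
\[
\TJF_m=\Gamma\bigl(\cE,\cO_\cE(me)\bigr)
\]
were studied by Bauer--Meier \cite{BM} and Lin--Yamashita \cite{LY}. Their $2$-local descent spectral sequences were computed by Tominaga \cite{Tom}, using a decomposition $\TJF_m\simeq\TMF\otimes P_m$ in which $P_m$ has $m$ cells. This finiteness has no counterpart in Borel cohomology. It holds because the formal group attached to $B\bT=K(\bZ,2)$ is the completion of a \emph{proper} group scheme.

A one-dimensional algebraic group of finite height has height at most two, so the theory does not carry over directly to height $n\ge3$. The topological automorphic forms $\TAF$ of Behrens--Lawson \cite{BL} reach height $n$ by means of $n$-dimensional abelian varieties. Only a one-dimensional summand of the formal group enters that construction, however, and it is natural to ask what takes the place of $\cE$ and of $\TJF_m$.

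We answer this question by enlarging the circle to a higher abelian group, that is, a product of the groups $B^{j-2}\bT$ with classifying spaces $K(\bZ,j)$. The Morava $K$-theory of these spaces was computed by Ravenel--Wilson \cite{RW}, and their Morava $E$-theory by Hopkins--Lurie \cite{HL}. The work closest to ours is that of Buchstaber--Lazarev \cite{BuL}. They found the isogeny types of the formal groups $\Spf K(n)^*K(\bZ,j)$, showed that these occur in dual pairs, and compared this duality to a principal polarization. Their results concern the closed point of Lubin--Tate space. We work over the whole Lubin--Tate spectrum, where algebraization meets an additional obstruction that depends on $n$ modulo $4$.

\subsection{Main results}

Fix a prime $p$ and $n\ge1$. Let $E$ be the Lubin--Tate spectrum of a formal group of height $n$ over $k=\overline{\bF}_p$. Consider a space
\[
X=\prod_{j=1}^{n+1}K(\Pi_j,j),
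\]
where each $\Pi_j$ is a finitely generated free abelian group. For a finite abelian $p$-group $M$ with Pontryagin dual $M^*$, put
\[
X_M=\prod_{j=1}^{n+1}K(M^*\otimes\Pi_j,\,j-1).
\]
The assignment $M\mapsto\Spec E^{X_M}$ is a spectral $p$-divisible group $\bG_X$ (Lemma \ref{lem:GX}).

\begin{defn}
An \emph{$X$-oriented abelian scheme} over $E$ is a spectral abelian scheme $\cA$ over $E$ together with an equivalence $\cA[p^\infty]\simeq\bG_X$.
\end{defn}

If $X$ is simply connected, the formal completion of such an $\cA$ is $\Spf E^X$ (Proposition \ref{prop:completion}). For $n=2$ and $X=B\bT$ we recover oriented elliptic curves over $E$.

\begin{defn}\label{def:level}
A \emph{level} on $X$ is a family of bilinear maps $q\colon\Pi_j\times\Pi_{j'}\to\bZ$, for $j+j'=n+2$, such that $q(y,x)=(-1)^{jj'}q(x,y)$. It is \emph{nondegenerate} if each adjoint $q_j\colon\Pi_j\to\Hom(\Pi_{j'},\bZ)$ is a rational isomorphism. In that case we put
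\[
N(q)=\prod_{j=1}^{n+1}|\coker q_j|^{\frac12\binom n{j-1}}.
\]
\end{defn}

Rationally, levels are the classes in $H^{n+2}(X;\bQ)$ that are quadratic in the fundamental classes. They are the levels of abelian Chern--Simons theories in dimension $n+1$. A polarization of the classical abelian scheme underlying $\cA$ determines a $\bZ_p$-valued level through its Weil pairing (Proposition \ref{prop:levels}).

\begin{thm}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item There is an $X$-oriented abelian scheme over $E$.
\item The space $X$ has a nondegenerate level.
\item We have $\rank\Pi_j=\rank\Pi_{n+2-j}$ for all $j$, and if $4\mid n$ then $\rank\Pi_{n/2+1}$ is even.
\end{enumerate}
Every nondegenerate level $q$ is the level of a polarization of degree $N(q)^2$ on an $X$-oriented abelian scheme of dimension
\[
g=\frac12\sum_j\binom n{j-1}\rank\Pi_j .
\]
\end{thm}

Proposition \ref{prop:classification} classifies all polarized $X$-oriented abelian schemes. The next theorem produces the corresponding Jacobi forms.

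\begin{thm}\label{thm:local}
Let $p$ be odd, and let $\cA$ be an $X$-oriented abelian scheme of dimension $g$ with a polarization $\lambda$ of level $q$ and degree $N(q)^2$. Then $\lambda$ is induced by a line bundle $\cL$ on $\cA$. The spectra
\[
\TJF_m(\cA,\cL)\coloneqq\Gamma(\cA,\cL^{\otimes m})
\]
are finite free $E$-modules. More precisely:
\begin{enumerate}
\item for $m>0$, there is a basis of $N(mq)=m^gN(q)$ elements of degree $0$;
\item for $m<0$, there is a basis of $|m|^gN(q)$ elements of degree $-g$;
\item for $m=0$, there is a basis with $\binom gs$ elements of degree $-s$ for each $s$.
\end{enumerate}
If $X$ is simply connected and $m>0$, Taylor expansion gives a map $\TJF_m(\cA,\cL)\to E^X$ that is injective on homotopy groups.
\end{thm}

The following table lists some examples, with $q$ unimodular.
\begin{center}
\begin{tabular}{c|c|c|c}
height & $X$ & $\dim\cA$ & rank of $\TJF_m$\\ \hline
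$2$ & $K(\bZ,2)$ & $1$ & $m$\\
$n\ge2$ & $K(\bZ,2)\times K(\bZ,n)$ & $n$ & $m^n$\\
$4$ & $K(\bZ,3)$ & $\cA$ does not exist & --\\
$4$ & $K(\bZ,3)\times K(\bZ,3)$ & $6$ & $m^6$\\
$6$ & $K(\bZ,4)$ & $10$ & $m^{10}$\\
$10$ & $K(\bZ,6)$ & $126$ & $m^{126}$
\end{tabular}
\end{center}
The first row is the base change of $\TMF\otimes P_m$ to $E$. Condition (3) of Theorem \ref{thm:main} shows that the second row is the smallest way to complete $B\bT$ when $n\ge3$. That row has a global form.

\begin{thm}\label{thm:global}
Let $n\ge2$ and let $p$ be any prime that splits in an imaginary quadratic field $F$. Let $(\cM,\Otop)$ be the $p$-adic unitary Shimura stack of signature $(1,n-1)$ for $F$, with its sheaf of topological automorphic forms (Section \ref{sec:TAF}). The universal abelian scheme $\pi\colon A\to\cM$ and its canonical ample line bundle $L$ lift to a spectral abelian scheme $\cA$ over $(\cM,\Otop)$ and a line bundle $\cL$ on $\cA$, with the following properties.
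\begin{enumerate}
\item Over the Lubin--Tate spectrum of each point of height $n$, the abelian scheme $\cA$ is oriented by $K(\bZ,2)\times K(\bZ,n)$. The level of its principal polarization is a unit multiple of the product of the two fundamental classes.
\item For $m\ge1$, the $\Otop$-module $\pi_*\cL^{\otimes m}$ is locally free of rank $(2m)^n$. Its global sections $\TJF^{(n)}_m$ form a $\TAF$-module with a descent spectral sequence
\[
H^s\bigl(A;\,\pi^*\omega^{t}\otimes L^{m}\bigr)\Longrightarrow\pi_{2t-s}\TJF^{(n)}_m .
\]
\end{enumerate}
\end{thm}

The zero-line consists of the Jacobi forms of weight $t$ and index $m$ for the unitary group, in the geometric sense of sections over the universal abelian scheme. Thus the entire abelian scheme of Behrens--Lawson has a topological meaning: at height $n$, the complementary summand of its formal group is the $E$-theory of $K(\bZ,n)$.

We do not construct a genuine stable homotopy category for higher groups, and we do not compute differentials in the spectral sequence above. The global theorem is proved only for $K(\bZ,2)\times K(\bZ,n)$.

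\subsection{Outline of the argument}
\begin{enumerate}
\item \textbf{Levels and Weil pairings.} The Tate module of $\bG_X$ is a sum of exterior powers of the Lubin--Tate Tate module, whose monodromy group is all of $\GL_n(\bZ_p)$. Hence every Weil pairing is the wedge product tensored with a level. This gives the necessity in Theorem \ref{thm:main}.
\item \textbf{Algebraization.} We realize a given level on an abelian variety over $k$. The polarization deforms over all of Lubin--Tate space, so the deformation is algebraic. Lurie's Serre--Tate theorem lifts it to $E$.
\item \textbf{Theta bundles.} The obstructions to lifting a line bundle lie in groups that are in general nonzero when $g\ge4$. We show that they vanish by comparing eigenvalues of multiplication maps.
\item \textbf{The global case.} Spectral Cartier duality supplies the complementary summand and the polarization over $\TAF$. The chromatic Fourier transform identifies that summand at height $n$.
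\end{enumerate}

The condition modulo $4$ has two familiar analogues. One is in Satake's classification of embeddings of Hermitian domains into Siegel space by exterior powers \cite{Satake}. The other is the existence of self-dual fields in dimensions $4r+2$, whose partition functions are theta functions on intermediate Jacobians \cite{Witten,HS}. Neither is used in the proofs.

\subsection{Organization of the paper}
Section \ref{sec:prelim} states the results that we quote. Section \ref{sec:levels} compares levels with Weil pairings. Theorems \ref{thm:main}, \ref{thm:local} and \ref{thm:global} are proved in Sections \ref{sec:oriented}, \ref{sec:theta} and \ref{sec:TAF}, respectively.

\subsection{Conventions}
\begin{enumerate}
\item We write $R=\pi_0E\cong W(k)[[u_1,\dots,u_{n-1}]]$ and $K$ for its fraction field. We write $G$ for the universal deformation over $R$, regarded as a $p$-divisible group, and $T$ for its Tate module over $\overline K$.
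\item A spectral abelian scheme is a strict abelian variety in the sense of \cite[\S1.5]{LurieI}; in particular it is flat. Flat objects over an $\Einf$-ring and over its connective cover are equivalent, and we pass freely between them.
\item The symbols $\cA,\bG,\cL$ denote spectral objects, and $A,G,L$ denote their underlying classical objects. A polarization of $\cA$ means a polarization of $A$.
\item The superscript $\vee$ denotes the Cartier dual or the dual abelian scheme. A \emph{quasi-polarization} of a $p$-divisible group $H$ is an isogeny $\beta\colon H\to H^\vee$ with $\beta^\vee=-\beta$. A polarization of an abelian scheme induces a quasi-polarization of its $p$-divisible group.
\item We write $E^Y$ for the $\Einf$-algebra of $E$-valued cochains on a space $Y$.
\end{enumerate}

\section{Preliminary}\label{sec:prelim}

We begin with the topological input.

\begin{thm}[{\cite{RW}, \cite[Theorem 3.4.1 and \S3.5]{HL}}]\label{thm:RW}
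Let $0\le i\le n$. For each finite abelian $p$-group $M$, the $E$-module $E^{K(M^*,i)}$ is finite free on generators of degree $0$. The functor $M\mapsto\Spec\pi_0E^{K(M^*,i)}$ is a $p$-divisible group $G^{(i)}$ over $R$. We have $G^{(1)}=G$, and the cup product identifies the Tate module of $G^{(i)}$ with $\ext iT$ as a $\Gal(\overline K/K)$-module.
\end{thm}

Here we describe a $p$-divisible group $H$ by the functor $M\mapsto H[M]=\Hom(M,H)$. In the spectral setting, such a group is a contravariant functor from finite abelian $p$-groups to finite flat group schemes that preserves short exact sequences \cite[\S6.5]{LurieI}.

\begin{lem}\label{lem:GX}
The functor $M\mapsto\Spec E^{X_M}$ is a spectral $p$-divisible group $\bG_X$ over $E$. Its underlying $p$-divisible group is $G_X=\bigoplus_jG^{(j-1)}\otimes\Pi_j$, with Tate module
\[
T_X=\bigoplus_j\ext{j-1}T\otimes\Pi_j .
\]
\end{lem}

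\begin{proof}
By Theorem \ref{thm:RW} and the K\"unneth formula, each $E^{X_M}$ is finite flat over $E$ and the functor preserves finite products. Its source is additive, so it takes values in abelian group objects. A map of flat $E$-algebras is an equivalence, or is faithfully flat, if and only if it is so on $\pi_0$. Moreover, $\pi_0$ commutes with pushouts along flat maps. Exactness can therefore be checked on $\pi_0$, where it is part of Theorem \ref{thm:RW}.
\end{proof}

Let $\AVar_g(B)$ and $\BT_{2g}(B)$ denote the $\infty$-categories of spectral abelian schemes of dimension $g$ and of $p$-divisible groups of height $2g$ over $B$.

\begin{thm}[{\cite[Theorem 7.0.1 and \S7.4]{LurieI}}]\label{thm:ST}
Let $B$ be a connective $\Einf$-ring such that $\pi_aB$ is $p$-complete for all $a>0$. Then the square
\[
\xymatrix{
\AVar_g(B)\ar[r]\ar[d]&\BT_{2g}(B)\ar[d]\\
\AVar_g(\pi_0B)\ar[r]&\BT_{2g}(\pi_0B)
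}
\]
is a pullback.
\end{thm}

We also use the following classical results.

\begin{thm}\label{thm:classical}\leavevmode
\begin{enumerate}
\item \cite[Proposition 4.3]{Drinfeld} The homomorphism $\Gal(\overline K/K)\to\GL(T)$ is surjective.
\item \cite[Theorem 4]{Tate67} The Tate module is a fully faithful functor from $p$-divisible groups over $R$ to $\Gal(\overline K/K)$-modules.
\item \cite{Tate69} A $p$-divisible group over $k$ that is isogenous to its dual is isogenous to the $p$-divisible group of an abelian variety.
\item \cite[Theorem 1.2.1]{Katz} Over an Artin local ring with residue field $k$, the category of abelian schemes is equivalent to the category of abelian varieties over $k$ equipped with a lift of their $p$-divisible group.
\end{enumerate}
\end{thm}

Statement (1) is the generic form of Drinfeld's theorem that the ring of level $p^r$ structures is regular local, and hence a domain. Statement (3) is the Honda--Serre solution of Manin's problem on symmetric Newton polygons.

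\section{Levels and Weil Pairings}\label{sec:levels}

\begin{lem}\label{lem:det}
For $1\le i\le n$ the group $G^{(i)}$ is connected. Moreover, $G^{(n)}\cong\mu_{p^\infty}$.
\end{lem}

\begin{proof}
The ring $R$ is complete local with algebraically closed residue field, so the \'etale quotient of $G^{(i)}$ is constant. Its Tate module is thus a torsion-free quotient of $\ext iT$ with trivial Galois action. By Theorem \ref{thm:classical}(1), some Galois element acts on $T$ by the scalar $1+p$. It acts on $\ext iT$ by $(1+p)^i\ne1$, so the quotient is zero.

The group $G^{(n)}$ is connected of height one, so it has dimension one. Its dual is \'etale of height one, and hence is $\bQ_p/\bZ_p$.
\end{proof}

We fix an isomorphism $\ext nT\cong\bZ_p(1)$ once and for all. The wedge product then gives perfect Galois-equivariant pairings $\ext iT\times\ext{n-i}T\to\bZ_p(1)$.

\begin{lem}\label{lem:invariants}
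Let $0\le i,i'\le n$. A Galois-equivariant bilinear map $\ext iT\times\ext{i'}T\to\bZ_p(1)$ vanishes unless $i+i'=n$. If $i+i'=n$, it is a $\bZ_p$-multiple of the wedge product.
\end{lem}

\begin{proof}
By Theorem \ref{thm:classical}(1), the map is $\GL(T)$-equivariant with values in $\ext nT$. The scalar $1+p$ gives the first assertion.

For the second, perfectness of the wedge product identifies such maps with $\GL(T)$-equivariant endomorphisms of $\ext iT$. Choose a basis of $T$. The diagonal matrices act on the induced basis vectors of $\ext iT$ by distinct characters, so an equivariant endomorphism is diagonal. The permutation matrices permute these vectors transitively up to sign, so it is a scalar.
\end{proof}

Replacing $\bZ$ by $\bZ_p$ in Definition \ref{def:level} gives the notion of a \emph{$p$-adic level}. For such a level $q$, define a pairing $B_q\colon T_X\times T_X\to\bZ_p(1)$ by
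\begin{equation}\label{eq:Bq}
B_q(v\otimes x,\,w\otimes y)=(-1)^j\,q(x,y)\;v\wedge w .
\end{equation}
Here $v\in\ext{j-1}T$, $x\in\Pi_j$, $w\in\ext{j'-1}T$, $y\in\Pi_{j'}$ and $j+j'=n+2$. The pairing is zero on all other pairs of summands.

\begin{prop}\label{prop:levels}
There is a bijection $q\mapsto\beta_q$ from $p$-adic levels on $X$ to homomorphisms $\beta\colon G_X\to G_X^\vee$ with $\beta^\vee=-\beta$, such that $\beta_q$ induces $B_q$ on Tate modules. The map $\beta_q$ is an isogeny if and only if $q$ is nondegenerate. If $q$ is integral and nondegenerate, then $N(q)$ is an integer and $\deg\beta_q$ is the $p$-part of $N(q)^2$.
\end{prop}

\begin{proof}
The Tate module of $G_X^\vee$ is $\Hom(T_X,\bZ_p(1))$. By Theorem \ref{thm:classical}(2), homomorphisms $G_X\to G_X^\vee$ correspond to Galois-equivariant pairings on $T_X$, and the condition $\beta^\vee=-\beta$ corresponds to antisymmetry. By Lemma \ref{lem:invariants}, each such pairing has the form \eqref{eq:Bq} for a unique family of bilinear maps $q$, with no symmetry yet imposed. Since $w\wedge v=(-1)^{(j-1)(j'-1)}v\wedge w$, we have
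\[
B_q(w\otimes y,\,v\otimes x)=(-1)^{j'+(j-1)(j'-1)}q(y,x)\,v\wedge w=-(-1)^{j}(-1)^{jj'}q(y,x)\,v\wedge w .
\]
Thus $B_q$ is antisymmetric exactly when $q(x,y)=(-1)^{jj'}q(y,x)$.

On the $j$-th summand of $T_X$, the adjoint of $B_q$ is the tensor product of $\pm q_j$ with an isomorphism between free modules of rank $\binom n{j-1}$. So the adjoint is a rational isomorphism exactly when $q$ is nondegenerate. By Theorem \ref{thm:classical}(2), this holds exactly when $\beta_q$ is an isogeny. The degree of $\beta_q$ is then the order of the cokernel of the adjoint, which for integral $q$ is the $p$-part of $N(q)^2$.

Finally, let $q$ be integral. Formula \eqref{eq:Bq} with $\bZ^n$ in place of $T$ defines an integral alternating form of determinant $N(q)^2$. Hence $N(q)$ is the absolute value of its Pfaffian.
\end{proof}

If $\cA$ is $X$-oriented, a polarization of $\cA$ induces $\beta_q$ for a unique nondegenerate $p$-adic level $q$. We call $q$ the \emph{level} of the polarization.

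\section{Oriented Abelian Schemes}\label{sec:oriented}

We first work over the residue field. The following lemma is well known, and we include a proof because we need the quasi-polarization exactly and not only up to a scalar.

\begin{lem}\label{lem:closed}
Let $(H,\beta)$ be a quasi-polarized $p$-divisible group over $k$. There is a polarized abelian variety $(A_0,\lambda_0)$ over $k$ with $(A_0[p^\infty],\lambda_0)\cong(H,\beta)$ and $\deg\lambda_0=\deg\beta$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:classical}(3), $H$ is isogenous to $A_1[p^\infty]$ for some abelian variety $A_1$. After an isogeny we may assume that $A_1$ has a principal polarization $\lambda_1$ \cite[\S23]{Mumford}.

We claim that there is a quasi-isogeny $\rho\colon H\to A_1[p^\infty]$ with $\rho^\vee\lambda_1\rho=\beta$. Work up to isogeny and decompose by slopes. A quasi-polarization pairs the part $H_s$ of slope $s$ with $H_{1-s}$. For $s<\frac12$ it identifies $H_s\oplus H_{1-s}$ with $H_s\oplus H_s^\vee$ carrying the standard alternating form, so this summand is determined by $H_s$.

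The part of slope $\frac12$ is a power $C[p^\infty]^h$, where $C$ is a supersingular elliptic curve. Comparison with the product polarization identifies its quasi-polarizations with the nondegenerate Hermitian forms on $D^h$. Here $D$ is the quaternion division algebra over $\bQ_p$ with its canonical involution. Such a form can be diagonalized with entries in $\bQ_p^\times$, and every element of $\bQ_p^\times$ is a reduced norm. So all these forms are isomorphic, which proves the claim.

There is an abelian variety $A_0$ with $A_0[p^\infty]\cong H$ and an element of $\Hom(A_0,A_1)[1/p]$, invertible after inverting $p$, that induces $\rho$. Put $\lambda_0=\rho^\vee\lambda_1\rho\in\Hom(A_0,A_0^\vee)[1/p]$. It induces the homomorphism $\beta$ on $p$-divisible groups, so it is itself a homomorphism. A positive multiple of $\lambda_0$ is a polarization, so $\lambda_0$ is a polarization. Its kernel is $p$-primary and hence equals $\ker\beta$.
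\end{proof}

\begin{prop}\label{prop:classification}
Let $q$ be a nondegenerate $p$-adic level on $X$. Passage to the closed fiber is an equivalence between
\begin{enumerate}
\item the $\infty$-groupoid of $X$-oriented abelian schemes over $E$ with a polarization of level $q$, and
\item the groupoid of polarized abelian varieties $(A_0,\lambda_0)$ over $k$ with an isomorphism $(A_0[p^\infty],\lambda_0)\cong(G_X,\beta_q)\otimes_Rk$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:ST} to $B=\tau_{\ge0}E$ and take the fibers of the horizontal maps over $\bG_X$ and $G_X$. This identifies $X$-oriented abelian schemes with classical abelian schemes $A$ over $R$ equipped with an isomorphism $A[p^\infty]\cong G_X$. So (1) is the groupoid of such $A$ together with a polarization inducing $\beta_q$.

Let $\mathfrak m$ be the maximal ideal of $R$, and suppose an object of (2) is given. By Theorem \ref{thm:classical}(4), $A_0$ lifts uniquely to a compatible system of abelian schemes $A_r$ over $R/\mathfrak m^{r+1}$ with $p$-divisible groups $G_X\otimes R/\mathfrak m^{r+1}$. Since $\beta_q$ is defined over $R$, the same theorem lifts $\lambda_0$ uniquely to maps $\lambda_r\colon A_r\to A_r^\vee$.

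Pulling back the Poincar\'e bundles along $(1,\lambda_r)$ gives a compatible system of line bundles, ample on $A_0$. By Grothendieck's existence theorem \cite[5.4.1 and 5.4.5]{EGA}, the system $(A_r,\lambda_r)$ comes from a unique abelian scheme $A$ over $R$ with a homomorphism $\lambda\colon A\to A^\vee$. This homomorphism is symmetric by rigidity, and it is a polarization because it is one on the closed fiber. The isomorphisms of $p$-divisible groups algebraize because each $A[p^s]$ is finite over $R$.

This proves essential surjectivity. Full faithfulness follows from Theorem \ref{thm:classical}(4) and \cite[5.4.1]{EGA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $j\ne j'$, a nondegenerate pairing of $\Pi_j$ with $\Pi_{j'}$ exists exactly when the ranks agree. The case $j=j'=\frac n2+1$ occurs only for even $n$. There $q$ must be symmetric if $n\equiv2\pmod4$ and alternating if $4\mid n$. Hence (2) and (3) are equivalent. The same argument shows that they are equivalent to the existence of a nondegenerate $p$-adic level.

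Suppose that $\cA$ is $X$-oriented. The abelian variety $A_K$ has a polarization over $K$. Its Weil pairing is a nondegenerate, antisymmetric, Galois-equivariant pairing on $T_X$. As in the proof of Proposition \ref{prop:levels}, it equals $B_q$ for a nondegenerate $p$-adic level $q$. So (1) implies (3).

Conversely, let $q$ be a nondegenerate level. Apply Lemma \ref{lem:closed} to $(G_X,\beta_q)\otimes_Rk$. By Proposition \ref{prop:levels}, the resulting polarization has degree equal to the $p$-part of $N(q)^2$. Pull it back along an isogeny whose degree is the prime-to-$p$ part of $N(q)$. This preserves the quasi-polarized $p$-divisible group and makes the degree $N(q)^2$. Proposition \ref{prop:classification} now gives an $X$-oriented abelian scheme with a polarization of level $q$ and degree $N(q)^2$. Its dimension is half the rank of $T_X$.
\end{proof}

We next relate an oriented abelian scheme to the cohomology of $X$ itself.

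\begin{prop}\label{prop:completion}
Suppose that $\Pi_1=0$ and that $\cA$ is $X$-oriented. The completion of $\cO_\cA$ at the origin of the closed fiber is equivalent to $E^X$ as an $\Einf$-$E$-algebra.
\end{prop}

\begin{proof}
By Lemma \ref{lem:det}, $A[p^\infty]$ is connected. So the completed local ring of $A$ is $\lim_r\cO(A[p^r])$ \cite[Proposition 1]{Tate67}, and the transition maps in this limit are surjective. By flatness, the map from the completion of $\cO_\cA$ to $\lim_r\cO(\cA[p^r])$ is an isomorphism on homotopy groups.

By the orientation, this limit is $E^Y$, where
\[
Y=\prod_jK(\Pi_j[1/p]/\Pi_j,\,j-1).
\]
The Bockstein $Y\to X$ is the fiber of $X\to\prod_jK(\Pi_j[1/p],j)$, whose target is simply connected and mod $p$ acyclic. Hence $Y\to X$ is a mod $p$ homology equivalence. Since $E$ is $p$-complete, $E^X\simeq E^Y$.
\end{proof}

\begin{rem}
The parity condition cannot be seen on the closed fiber or on any Artinian thickening of it. Take $n=4$ and $X=K(\bZ,3)$. The wedge product and Theorem \ref{thm:classical}(2) give $G^{(2)}\cong(G^{(2)})^\vee$. By Theorem \ref{thm:classical}(3) and (4), $G^{(2)}$ is the $p$-divisible group of a \emph{formal} abelian threefold over $\Spf R$. The self-duality is symmetric and not alternating, and Theorem \ref{thm:main} says that no such formal threefold is algebraic.
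\end{rem}

\section{Theta Bundles and Jacobi Forms}\label{sec:theta}

In this section $p$ is odd. We use the following facts about an abelian scheme $A$ of dimension $g$ over $R$; see \cite[2.5.2]{BBM} and \cite[\S\S6 and 16]{Mumford}.
\begin{itemize}
\item The module $H^1(A;\cO)$ is free of rank $g$, and $H^s(A;\cO)=\ext sH^1(A;\cO)$. Multiplication by an integer $c$ on $A$ acts on $H^s(A;\cO)$ by $c^s$.
\item A symmetric line bundle $L$ satisfies $[c]^*L\cong L^{c^2}$.
\item Let $L$ be ample and induce a polarization of degree $N^2$. For $m\ne0$, the cohomology of $L^m$ is free of rank $|m|^gN$. It is concentrated in degree $0$ if $m>0$ and in degree $g$ if $m<0$.
\end{itemize}

\begin{lem}\label{lem:sqrt}
Every polarization $\lambda$ of $A$ is induced by a symmetric line bundle.
\end{lem}

\begin{proof}
Let $P$ be the Poincar\'e bundle. The symmetric line bundle $M=(1,\lambda)^*P$ induces $2\lambda$. Over the algebraically closed field $k$, choose a symmetric line bundle $L_0$ inducing $\lambda_k$. Then $L_0^2\cong M_k$.

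At each step from $R/\mathfrak m^r$ to $R/\mathfrak m^{r+1}$, both the obstruction to lifting a line bundle and the ambiguity of a lift lie in groups on which $2$ is invertible. So $L_0$ lifts uniquely to a square root of $M$ at each step. These lifts are symmetric by uniqueness. They algebraize to a symmetric line bundle $L$ with $L^2\cong M$. Since $\Hom(A,A^\vee)$ is torsion-free, $L$ induces $\lambda$.
\end{proof}

\begin{prop}\label{prop:lift}
Let $\cA$ be a spectral abelian scheme over $E$, and put $c=p-1$. Every symmetric line bundle $L$ on $A$ lifts to a line bundle $\cL$ on $\cA$ with $[c]^*\cL\simeq\cL^{\otimes c^2}$. Such a lift is unique up to equivalence.
\end{prop}

\begin{proof}
Work over $\tau_{\ge0}E$. For even $a\ge0$, put
\[
\Pic_a=H^1(A;\tau_{\le a}gl_1\cO_\cA).
\]
Then $\Pic_0=\Pic(A)$. For $a>0$, the sheaf $\pi_agl_1\cO_\cA$ is $\cO_A\otimes_R\pi_aE$. This is zero for odd $a$ and isomorphic to $\cO_A$ for even $a$. The Postnikov tower therefore gives exact sequences
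\[
H^{a+1}(A;\cO)\longrightarrow\Pic_a\longrightarrow\Pic_{a-2}\xrightarrow{\ o\ }H^{a+2}(A;\cO)\qquad(a=2,4,\dots).
\]
The outer groups vanish for $a\ge g$. So for large $a$, the group $\Pic_a$ is the group of line bundles on $\cA$.

The endomorphism $[c]$ of $\cA$ acts on these sequences. Put $\theta=[c]^*-c^2$, writing the groups additively.
\begin{itemize}
\item On $H^{a+2}(A;\cO)$, the operator $\theta$ is multiplication by $c^{a+2}-c^2\ne0$. It is injective because this module is free over $R$.
\item On $H^{a+1}(A;\cO)$, it is multiplication by $c^{a+1}-c^2\equiv-2\pmod p$, which is a unit. Hence $\theta$ is bijective on the image $I$ of this group in $\Pic_a$.
\end{itemize}

Let $\ell\in\Pic_{a-2}$ satisfy $\theta\ell=0$. Then $\theta o(\ell)=0$, so $o(\ell)=0$ and $\ell$ has a lift $\ell'\in\Pic_a$. We have $\theta\ell'\in I$, so there is a unique $z\in I$ with $\theta(\ell'+z)=0$. Thus the kernel of $\theta$ on $\Pic_a$ maps bijectively to its kernel on $\Pic_{a-2}$. The class of $L$ lies in the kernel on $\Pic_0$, and the result follows by induction.
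\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Lemma \ref{lem:sqrt} and Proposition \ref{prop:lift} provide $\cL$. The descent spectral sequence on $\cA$ has the form
\[
H^s(A;L^m)\otimes_R\pi_tE\Longrightarrow\pi_{t-s}\TJF_m(\cA,\cL),
\]
and it is concentrated in the range $0\le s\le g$. For $m\ne0$ it lies on a single line, which is free over $\pi_*E$ of rank $|m|^gN(q)$. This proves (1) and (2). The equality $N(mq)=m^gN(q)$ follows from Definition \ref{def:level} and the formula for $g$.

For $m=0$, the endomorphism $[2]$ acts on the spectral sequence, by $2^s$ on the $s$-line. Hence $(2^{s+r}-2^s)d_r=0$ on that line. The $E_2$-page is torsion-free, so all differentials vanish by induction on $r$. This proves (3).

Finally, suppose that $X$ is simply connected. The line bundle $\cL$ is trivial near the origin of the closed fiber. A trivialization and Proposition \ref{prop:completion} give a map $\TJF_m(\cA,\cL)\to E^X$. For $m>0$ both sides are even, and on $\pi_0$ the map sends a section of $L^m$ to its image in the completed local ring. This is injective because $A$ is an integral Noetherian scheme.
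\end{proof}

\begin{rem}
Suppose that $n=2$, that $\cA$ is an oriented elliptic curve, and that $L=\cO(e)$. The outer groups in the exact sequences above vanish, so $\cL=\cO_\cA(e)$. Hence $\TJF_m(\cA,\cL)\simeq E\otimes_{\TMF}\TJF_m$, and its rank $m$ counts the cells of $P_m$. In general $N(q)^2$ is the order of
\[
\bigoplus_jH^{j-1}\bigl((S^1)^n;\coker q_j\bigr).
\]
So the rank agrees with the usual count of states of abelian Chern--Simons theory on the $n$-torus.
\end{rem}

\begin{rem}
There is also an analogue of the ring $\TJF_\infty$. Choose $\vartheta\in\pi_0\TJF_1(\cA,\cL)$ that is nonzero modulo $\mathfrak m$. Since $L$ is ample, the open subscheme $\cA_\vartheta$ on which $\vartheta$ does not vanish is affine. The colimit of the spectra $\TJF_m(\cA,\cL)$ along multiplication by $\vartheta$ is $\Gamma(\cA_\vartheta,\cO)$. This is an even $\Einf$-$E$-algebra whose $\pi_0$ is smooth over $R$ of relative dimension $g$.
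\end{rem}

\section{Jacobi Forms over Topological Automorphic Forms}\label{sec:TAF}

Let $n\ge2$, and let $p=u\bar u$ be any prime that splits in $F$. Let $\cM$ be the formal stack over $\Spf\bZ_p$ that classifies triples $(A,\iota,\lambda)$, where
\begin{itemize}
\item $A$ is an abelian scheme of dimension $n$ and $\lambda$ is a principal polarization,
\item $\iota\colon\cO_F\to\End(A)$ takes complex conjugation to the Rosati involution, and
\item the $p$-divisible group $H=A[u^\infty]$ has dimension one.
\end{itemize}
The polarization identifies $A[\bar u^\infty]$ with $H^\vee$. In these terms,
\begin{equation}\label{eq:hyperbolic}
A[p^\infty]=H\times H^\vee,\qquad A^\vee[p^\infty]=H^\vee\times H,\qquad\lambda(x,y)=(y,-x).
\end{equation}
By the classical Serre--Tate theorem, deforming $(A,\iota,\lambda)$ is therefore the same as deforming $H$. A point of $\cM(k)$ has \emph{height $n$} if $H$ is connected there; such points exist \cite[Chapter 14]{BL}.

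Write $\omega$ for the line bundle of invariant differentials of $H$. The canonical ample line bundle is $L=(1,\lambda)^*P$, where $P$ is the Poincar\'e bundle. It induces the polarization $2\lambda$.

We quote three results. The first is Lurie's realization theorem.

\begin{thm}[{\cite[Chapter 8]{BL}, \cite{LurieII}, \cite{Davies}}]\label{thm:Lurie}
The \'etale site of $\cM$ carries a sheaf $\Otop$ of $\Einf$-rings and a spectral $p$-divisible group $\bG$ over $\Otop$ that lifts $H$. For an affine \'etale $U\to\cM$, we have $\pi_{2t}\Otop(U)=\omega^t(U)$, and the odd homotopy groups vanish. At a point of height $n$, the completed stalk of $\Otop$ is the Lubin--Tate spectrum $E$ of $H$, and the base change of $\bG$ to $E$ is $\bG_{K(\bZ,2)}$.
\end{thm}

We write $\TAF=\Gamma(\cM,\Otop)$ for this form of topological automorphic forms.

\begin{thm}[{\cite[\S\S5.6, 6.6 and 6.8]{LurieI}}]\label{thm:dual}
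A spectral $p$-divisible group $\bG$ has a Cartier dual $\bG^\vee$, and $\bG^{\vee\vee}\simeq\bG$. The ring of functions on $\bG^\vee[M]$ is the linear dual of the ring of functions on $\bG[M^*]$. A spectral abelian scheme $\cA$ has a dual $\cA^\vee$, with a Poincar\'e line bundle $\cP$ on $\cA\times\cA^\vee$ and an equivalence $\cA^\vee[p^\infty]\simeq\cA[p^\infty]^\vee$. These constructions commute with base change and recover the classical ones over discrete rings.
\end{thm}

\begin{thm}[{\cite[Corollary 5.3.26]{HL}, \cite{BCSY}}]\label{thm:Fourier}
For $0\le i\le n$ there are equivalences of $\Einf$-$E$-algebras
\[
L_{K(n)}\bigl(E\otimes\Sigma^\infty_+K(M,i)\bigr)\simeq E^{K(M^*,\,n-i)},
\]
natural in the finite abelian $p$-group $M$.
\end{thm}

\begin{lem}\label{lem:EMdual}
For $1\le j\le n+1$ we have $\bG_{K(\bZ,j)}^\vee\simeq\bG_{K(\bZ,n+2-j)}$.
\end{lem}

\begin{proof}
The ring of functions on $\bG_{K(\bZ,j)}[M^*]$ is $E^{K(M,j-1)}$. Its linear dual is $L_{K(n)}(E\otimes\Sigma^\infty_+K(M,j-1))$, with multiplication induced by the group structure of $K(M,j-1)$. Theorem \ref{thm:Fourier} identifies this dual, naturally in $M$, with $E^{K(M^*,n+1-j)}$. The latter is the ring of functions on $\bG_{K(\bZ,n+2-j)}[M]$.
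\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $U=\Spf S\to\cM$ be affine and \'etale, and put $B_U=\tau_{\ge0}\Otop(U)$. The homotopy groups of $B_U$ are finite projective $S$-modules, and so they are $p$-complete. The universal abelian scheme over $U$ is polarized, so it algebraizes to an abelian scheme $A_S$ over $S$.

By \eqref{eq:hyperbolic}, the spectral $p$-divisible group $\bG\times\bG^\vee$ lifts $A_S[p^\infty]$. Theorem \ref{thm:ST} produces a spectral abelian scheme $\cA_U$ over $B_U$ that lifts $A_S$ and satisfies
\[
\cA_U[p^\infty]\simeq\bG\times\bG^\vee .
\]
By Theorem \ref{thm:dual}, the dual $\cA_U^\vee$ lifts $A_S^\vee$ and has $p$-divisible group $\bG^\vee\times\bG$. The formula $(x,y)\mapsto(y,-x)$ defines an equivalence between these two spectral $p$-divisible groups, and it lifts the isomorphism induced by $\lambda$. A second application of Theorem \ref{thm:ST} gives an equivalence $\widetilde\lambda\colon\cA_U\to\cA_U^\vee$ that lifts $\lambda$. Put
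\[
\cL_U=(1,\widetilde\lambda)^*\cP .
\]
The square in Theorem \ref{thm:ST} is natural in $B$, and all the data used above are compatible with restriction in $U$. Hence the pairs $(\cA_U,\cL_U)$ are coherently compatible with base change. Extending scalars from $B_U$ to $\Otop(U)$ defines $\cA$ and $\cL$.

At a point of height $n$, Theorem \ref{thm:Lurie} and Lemma \ref{lem:EMdual} give
\[
\cA_E[p^\infty]\simeq\bG_{K(\bZ,2)}\times\bG_{K(\bZ,2)}^\vee\simeq\bG_{K(\bZ,2)\times K(\bZ,n)} .
\]
By \eqref{eq:hyperbolic}, the Weil pairing of $\lambda$ is perfect and vanishes on each of the two factors. By Proposition \ref{prop:levels}, its level pairs the two fundamental classes with each other by a $p$-adic unit and has no other terms. This proves (1).

Let $m\ge1$. The bundle $L^m$ is ample and induces $2m\lambda$, which has degree $(2m)^{2n}$. So $H^s(A_S;L^m)=0$ for $s>0$, and $H^0(A_S;L^m)$ is projective of rank $(2m)^n$ and compatible with base change. The $\Otop(U)$-module $\cJ_m(U)$ of sections of $\cL^{\otimes m}$ over $U$ is therefore even, with
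\[
\pi_{2t}\cJ_m(U)\cong H^0(A_S;L^m)\otimes_S\omega^t(U).
\]
It follows that the modules $\cJ_m(U)$ form a locally free $\Otop$-module $\cJ_m=\pi_*\cL^{\otimes m}$ of rank $(2m)^n$. The descent spectral sequence for its global sections has $E_2$-term $H^s(\cM;\omega^t\otimes\pi_*L^m)$. The higher direct images of $L^m$ vanish, so the Leray spectral sequence and the projection formula identify this group with $H^s(A;\pi^*\omega^t\otimes L^m)$. This proves (2).
\end{proof}

\end{document}
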